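\documentclass[a4paper,12pt]{article}
\usepackage{amssymb,amsmath}
\newcommand{\ssl}{\mathsf{\Lambda}}
\newcommand{\Proj}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ep}{\varepsilon}
\newcommand{\cl}[1]{{\mathcal #1}}
\newcommand{\fr}[1]{{\mathfrak #1}}
\newcommand{\p}{{\mathfrak p}}
\newcommand{\Ct}{\widetilde{C}}
\newcommand{\Pic}{{\rm Pic}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\begin{document}

\title{The Density of Rational Points on Four-Nodal Cubic Surfaces over Number Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{center}
{\bf Abstract}
\end{center}

{\small
We prove the Manin--Peyre conjecture, with equidistribution, for every form of Cayley's cubic surface over every number field, and for every anticanonical height. If the four nodes are not all conjugate one need only remove the lines. If they are all conjugate one must also remove an explicit thin set.}

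\section{Introduction}

Let $K$ be a number field and let $E$ be an \'etale $K$-algebra of degree 4. If $x_1,\ldots,x_4$ denote the conjugates of $x\in E$, the equation
\[C:\; x_2x_3x_4+x_1x_3x_4+x_1x_2x_4+x_1x_2x_3=0\]
defines a cubic surface in $\Proj(E)\cong\Proj^3$. For $E=K^4$ this is Cayley's surface. Over $\overline{K}$ it is the only cubic surface with four nodes, and its automorphisms are the permutations of the $x_i$. Hence every four-nodal cubic surface over $K$ arises from some $E$. We write $U$ for the complement of the nine lines on $C$, and $\Ct$ for the minimal resolution.

Let $L$ be the splitting field of $E$, with Galois group $\Gamma\le S_4$. Suppose that $\Gamma$ has $\rho_1$ orbits on the four indices, and $\rho_2$ orbits on the three partitions $ij|kl$. Then $\Pic(\Ct)$ has rank $\rho=\rho_1+\rho_2$. An adelic metric on the anticanonical bundle of $\Ct$ gives a height $h$, and a Tamagawa measure $\tau$ on $\Ct(\mathbb{A}_K)$, which we take to include the usual convergence factors. The conjecture of Manin \cite{BM}, as refined by Peyre \cite{Pey}, predicts that the number of points of height at most $B$, outside a suitable exceptional set, is asymptotic to
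\[\alpha\,\tau(\Ct(\mathbb{A}_K))\,B(\log B)^{\rho-1},\]
where $\alpha$ is Peyre's effective cone constant. (The cohomological factor is 1, because $\Ct$ is a blow-up of $\Proj^2$.)

For $K=\Q$, $E=\Q^4$ and the height $\max|x_i|$, Heath-Brown \cite{HB} showed that the counting function of $U$ has order $B(\log B)^6$. In the same case Zhao \cite{Zhao} has recently obtained the asymptotic formula. For non-split forms there is a new phenomenon. Gao \cite{Gao} found an example in which the exceptional set has to be Zariski dense, on account of a double cover of $C$. Earlier work on cubic surfaces over fields other than $\Q$ includes that of Frei \cite{Frei}, on a toric surface, and of Derenthal and Frei \cite{DF}, on the $E_6$ surface over imaginary quadratic fields.

We shall settle the problem for all $K$, $E$ and $h$. Define the thin set
\[U_0=\{x\in U(K):\; {\rm disc}(E)N_{E/K}(x)\mbox{ is a square in }K\}.\]

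\begin{theorem}
For every continuous function $\phi$ on $\Ct(\mathbb{A}_K)$ we have
\[\sum_{\substack{x\in U(K)\setminus U_0\\ h(x)\le B}}\phi(x)
=\Big\{\alpha\int\phi\,d\tau+o(1)\Big\}B(\log B)^{\rho-1}\qquad(B\to\infty).\]
\end{theorem}

\begin{theorem}
The number of points of $U_0$ with height at most $B$ has exact order $B(\log B)^{\rho_2}$. Thus if $E$ is not a field, Theorem 1 holds for the whole of $U(K)$. If $E$ is a field, the formula with $\phi=1$ is false for every non-empty Zariski open subset of $U$.
\end{theorem}

In particular Cayley's surface itself has $(\alpha\tau(\Ct(\mathbb{A}_K))+o(1))B(\log B)^6$ non-trivial points over any number field. We do not obtain an explicit error term.

We count points of the universal torsor in boxes. The height attached to a box is a product $V_{12}V_{13}V_{14}$, and there are three ranges, according as none, one, or at least two of the factors exceed a further parameter $Q$. In the first range we use lattices of rank 3, and in the third we use lattices defined by the roots of a quadratic congruence. For the split surface over $\Q$ these correspond broadly to the two methods of \cite{Zhao}. In general, however, one may not single out an index or a partition, and three further ideas are needed. When $\Gamma$ fixes no partition we create a modulus for the congruence by passing to a vector bundle over the torsor. We reduce the second range to the first by rescaling the fibres of a conic bundle. Lastly, the boxes near the edges of the ranges are controlled by a concentration estimate for factorizations, Lemma 7, which takes the place of the upper bounds in \cite{HB}.

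\section{The Universal Torsor}

As in \cite{HB}, the letters $i,j,k,l$ stand for distinct indices. We fix a finite set $S$ of places of $K$, containing the infinite places, those above 2, and those which ramify in $L$. We take $S$ so large that the ring $R_F$ of $S$-integers is a principal ideal domain for each field $K\subseteq F\subseteq L$, and that the metric comes from the model below at all places outside $S$. By approximation we may suppose that $\phi$ involves only the places in $S$. We put $R=R_K$ and $K_S=\prod_{\nu\in S}K_\nu$, and $\p$ will be a prime of $R$. Measures are normalized so that $K_S/R$ and each completion $R_\p$ have volume 1. A smooth function is understood to be locally constant at the finite places.

Families of variables are always twisted by $\Gamma$. Thus an integral family $(y_i)$ has $y_i\in R_L$ and $\sigma(y_i)=y_{\sigma i}$ for $\sigma\in\Gamma$. Since $R_L/R$ is unramified, such families are the $R$-points of an affine space of the expected dimension.

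We use the coordinates of \cite[\S 2]{HB}, with the signs changed so as to make them symmetric under $S_4$. Take thirteen variables
\[y_i,\qquad z_{ij}=-z_{ji},\qquad v_{ij}=v_{ji}=-v_{kl},\]
and let $\cl{Y}$ be the $R$-scheme given by the equations
\begin{equation}\label{tor}
z_{ij}v_{ij}=y_jz_{ik}z_{il}-y_iz_{jk}z_{jl}
\end{equation}
and the coprimality conditions
\begin{equation}\label{cop}
(y_i,y_j)=(y_i,z_{ij})=(z_{ij},z_{ik})=(z_{ij},z_{kl})=1.
\end{equation}
On $\cl{Y}$ each $v_{ij}$ is coprime to $D=y_1y_2y_3y_4$, by (\ref{tor}), and we have
\begin{equation}\label{quad}
v_{ij}v_{ik}=z_{il}^2y_jy_k-z_{jk}^2y_iy_l.
\end{equation}
We set
\[\Delta=\prod_{i<j}z_{ij},\qquad u_i=\frac{\Delta y_i}{z_{ij}z_{ik}z_{il}},
\qquad x_i=y_jy_ky_lz_{ij}z_{ik}z_{il},\]
so that $x_iu_i=D\Delta$ and $x_1x_2x_3x_4=D^3\Delta^2$. When the $z_{ij}$ are coprime in pairs, the equations (\ref{tor}) can be solved for the $v_{ij}$, uniquely, if and only if
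\begin{equation}\label{lin}
u_1+u_2+u_3+u_4=0.
\end{equation}
Now $\Ct$ is the blow-up of the plane (\ref{lin}) at the six points $u_k=u_l=0$, and (\ref{cop}) says that $u$ is primitive and that $z_{ij}$ generates the ideal $(u_k,u_l)$. Hence $\cl{Y}$ is a universal torsor over $\Ct$; see also \cite{DT}. Its group $G$ is the quasi-trivial torus of dimension 7 which rescales $u$ and the $z_{ij}$, and $H^1(R,G)=0$ by our choice of $S$. Since $\Delta\in K\sqrt{{\rm disc}(E)}$ we have the following.

\begin{lemma}
The points of $U(K)$ correspond bijectively to the $G(R)$-orbits of points of $\cl{Y}(R)$ with no zero coordinate. A point lies in $U_0$ precisely when $D$ is a square in $K$.
\end{lemma}

We call an integral solution of (\ref{tor}) {\em admissible} if it has no zero coordinate and $D$ is not a square in $K$. The residue of $dy\,dz/\sum u_i$, multiplied by a suitable unit of $R_L$, is a gauge form $\omega$ on $\cl{Y}$. For a function $f$ on $\cl{Y}(K_S)$ we write
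\[I(f)=\int f\,|\omega|\cdot\prod_{\p}\frac{\#\cl{Y}(R/\p)}{N\p^9}.\]

We next describe the boxes. For $T>0$ let $[T]\in K_S^*$ have component $T^{1/[K:\Q]}$ at the infinite places, and 1 elsewhere. We write $t\prec T$ if $[T]^{-1}t$ lies in a fixed compact subset of $L\otimes K_S$. We put $|t|=\prod_{\nu\in S}|N_{L/K}t|_\nu^{1/[L:K]}$, so that $|[T]|=T$. An ideal $\fr{a}$ of $R_F$ contains $O(T^{[F:K]}/N\fr{a})$ non-zero elements $t\prec T$. Moreover a non-zero integer $t\prec H^A$ has $O(H^\ep)$ divisors $\prec H^A$, a fact which we call the divisor bound. Here and later $A$ is a large constant and $c$ a small positive one, not necessarily the same at each occurrence.

A box $\beta$ is a $\Gamma$-invariant choice of positive sizes $T$ for $u$ and $Z_{ij}$ for $z_{ij}$. We identify it with the vector $(\log T,\log Z_{ij})$ in ${\rm Hom}(\Pic(\Ct),\R)\cong\R^\rho$. With $P=\prod_{i<j}Z_{ij}$, the sizes of $y_i$, $v_{ij}$, $x_i$ and $\sqrt{D}$ are
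\[Y_i=\frac{T}{Z_{jk}Z_{jl}Z_{kl}},\qquad V_{ij}=\frac{T}{Z_{ij}Z_{kl}},\qquad
H=\frac{T^3}{P},\qquad Q=\frac{T^2}{P}.\]
In each of (\ref{tor}) and (\ref{quad}) all the terms have the same size. We also have
\begin{equation}\label{sizes}
H=V_{12}V_{13}V_{14},\qquad \frac{H}{P}=\frac{Q^3}{H},\qquad
Z_{ij}Z_{kl}=\frac{V_{ik}V_{il}}{Q}.
\end{equation}
The box defines an element $g_\beta=([T],[Z_{ij}])$ of $G(K_S)$. We call the coordinates of $g_\beta^{-1}p$ the {\em normalized} coordinates of $p$, and mark them with an asterisk. For a fixed continuous function $f\ge0$ of compact support on $\cl{Y}(K_S)$ we define
\[\cl{N}(\beta)=\cl{N}(\beta;f)=\sum_{p\in\cl{Y}(R)\ {\rm admissible}}f(g_\beta^{-1}p).\]
Note that, on the support of $f$, each pair in (\ref{cop}) is bounded away from $(0,0)$ at every place.

Let $\cl{B}$ be the set of boxes for which $T$ and the $Z_{ij}$ are powers of 2 and all the $Y_i,Z_{ij},V_{ij}$ are at least 1. Let $\cl{B}(H)$ consist of those with a given $H$. Then $\#\cl{B}(H)\ll\cl{L}^{\rho-1}$, where $\cl{L}=\log 2H$. Our two main estimates are the following.

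\begin{lemma}
Let $\mu$ be a fixed linear form in $\beta$, not proportional to $\log H$. Then for $W\ge1$ we have
\[\sum_{\beta\in\cl{B}(H),\;|\mu(\beta)|\le W}\cl{N}(\beta)\ll H\cl{L}^{\rho-1}(W/\cl{L})^c.\]
In particular the sum over all of $\cl{B}(H)$ is $O(H\cl{L}^{\rho-1})$.
\end{lemma}

\begin{lemma}
Let $\eta>0$. Then $\cl{N}(\beta)=\{I(f)+o(1)\}H$ as $H\to\infty$, uniformly for those $\beta\in\cl{B}(H)$ for which none of $Y_i$, $Z_{ij}$, $V_{ij}$, $V_{ij}/Q$ lies between $H^{-\eta}$ and $H^\eta$.
\end{lemma}

\section{Deduction of the Theorems}

The passage from the torsor to Peyre's constant follows Salberger \cite{Salb}; compare also \cite{BDW}. The metric gives a continuous function $h_S>0$ on $\cl{Y}(K_S)$ which agrees with $h$ on $\cl{Y}(R)$ and satisfies $h_S(g_\beta p)=Hh_S(p)$. By the unit theorem, $G(R)$ and the dyadic $g_\beta$ generate a cocompact lattice in $G(K_S)$. We may therefore choose a continuous $\xi\ge0$, of compact support on $\cl{Y}(K_S)$, whose translates by this lattice sum to 1. After translating $\xi$ we may assume that every coordinate $t$ has $|t|<1$ on its support. By Lemma 1 the sum in Theorem 1 is then
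\[\sum_{H\ll B}\;\sum_{\beta\in\cl{B}(H)}\cl{N}(\beta;\xi\phi\,1_{h_S\le B/H}),\]
where we may suppose that $\phi\ge0$.

By Lemma 2 the terms with $H\le\eta B$, and the boxes excluded in Lemma 3, contribute $O(\eta^cB(\log B)^{\rho-1})$ for large $B$. To the others we apply Lemma 3, bounding the cut-off above and below by members of a finite set of continuous functions. On letting $\eta\to0$ we are left with $\sum_{\beta\in\cl{B}}H\,I(\xi\phi\,1_{h_S\le B/H})$.

This unfolds to an integral over $\cl{Y}(K_S)/G(R)$. The map $\cl{Y}(K_S)\to\Ct(K_S)$ is surjective, and $|\omega|$ is $h_S$ times the product of the local Tamagawa measures on $\Ct(K_S)$ and the Haar measure on $G(K_S)$. By the class number formula, the kernel of $G(K_S)/G(R)\to{\rm Hom}(\Pic(\Ct),\R)$ has volume $\lim_{s\to1}(s-1)^\rho L_S(s,\Pic(\Ct_{\overline{K}}))$, when the measure $d\beta$ is normalized by the dual of $\Pic(\Ct)$. Moreover
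\[\#\cl{Y}(R/\p)N\p^{-9}=L_\p(1,\Pic(\Ct_{\overline{K}}))^{-1}\#\Ct(R/\p)N\p^{-2}.\]
These factors combine to give $\int\phi\,d\tau$. There remains, up to an error $O(B(\log B)^{\rho-2})$, the integral of $H\,d\beta$ over the part $H\le B$ of the cone $Y_i,Z_{ij},V_{ij}\ge1$. The thirteen negative curves generate the geometric effective cone \cite{DJT}, so this integral is asymptotic to $\alpha B(\log B)^{\rho-1}$. Theorem 1 follows.

For Theorem 2 we use the map
\[\Proj(E/K)\dashrightarrow C,\qquad x_i=(a_i-a_j)(a_i-a_k)(a_i-a_l).\]
Its base scheme consists of the three non-collinear reduced points $a_i=a_j$, $a_k=a_l$. Blowing these up we obtain a toric del Pezzo surface $C'$ of degree 6 and Picard rank $1+\rho_2$. The morphism $C'\to C$ is given by anticanonical sections, so it is finite of degree $6/3=2$. Since $\prod x_i=\prod_{i<j}(a_i-a_j)^2$, it restricts over $U$ to the \'etale cover obtained by extracting a square root of ${\rm disc}(E)N_{E/K}(x)$. Thus $U_0$ is the part of the image of $C'(K)$ which lies in $U$. By Batyrev and Tschinkel \cite{BT}, the torus in a smooth projective toric variety of Picard rank $r$ has $\asymp B(\log B)^{r-1}$ points of anticanonical height at most $B$. The six boundary curves of $C'$ map to lines, and a curve on $C$ other than a line has $O(B)$ points. This proves Theorem 2, since $\rho_2=\rho-1$ exactly when $E$ is a field.

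We also record a consequence of Lemma 2 alone, for use in proving Lemma 3. Let $\|x\|$ be the product over $S$ of the local norms of a vector $x$.

\begin{lemma}
There are $O(XH^\ep)$ integral vectors $x\prec H^A$ with $\|x\|\le X$ which represent points of $U(K)\setminus U_0$. Each arises from $O(H^\ep)$ admissible solutions of (\ref{tor}) with coordinates $\prec H^A$, whether or not (\ref{cop}) holds.
\end{lemma}

Indeed Lemma 2 shows that $O(B^{1+\ep})$ such points have height at most $B$. The first claim follows on summing over the content of $x$, and the second from the divisor bound.

\section{Basic Estimates}

We begin with a standard consequence of reduction theory for $GL_r$; see Godement \cite{God}.

\begin{lemma}
Let $K\subseteq F\subseteq L$. Every $R_F$-lattice in $(F\otimes K_S)^r$ has a basis $e_1,\ldots,e_r$ such that, for suitable $0<\lambda_1\le\ldots\le\lambda_r$, the matrix with columns $[\lambda_i]^{-1}e_i$ lies in a fixed compact subset of $GL_r(F\otimes K_S)$.
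\end{lemma}

We always apply this in normalized coordinates, and we write $\Omega=(\lambda_1\cdots\lambda_r)^{-1}$. The covolume then has order $\Omega^{-[F:K]}$, and $\sum t_ie_i\prec1$ if and only if $t_i\prec1/\lambda_i$ for each $i$. A fixed compact set which avoids the origin at every place contains $O(1)$ primitive vectors on any line, since two of them differ by a bounded unit. For $r=2$ such a set therefore contains
\begin{equation}\label{rank2}
O(1+\Omega^{[F:K]})
\end{equation}
primitive vectors. This is the analogue of \cite[Lemma 6]{HB}.

Next we need a uniform version of the sieve of Ekedahl \cite{Eke}.

\begin{lemma}
Let $\cl{Z}\subseteq\mathbb{A}^r_R$ be defined by $O(1)$ polynomials of bounded degree, with coefficients $\prec H^A$. Suppose that it has codimension at least 2 modulo every prime not dividing a certain non-zero $b\prec H^A$. Write $d_\p=\#\cl{Z}(R/\p)N\p^{-r}$. Let $H^\delta\le X_i\le H^A$, and let $F$ lie in a bounded family of smooth functions of compact support. Then the sum of $F(t_1/[X_1],\ldots,t_r/[X_r])$, over those $t\in R^r$ which avoid $\cl{Z}$ modulo every prime, is
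\[X_1\cdots X_r\Big\{\prod_\p(1-d_\p)\int F+O(H^{-c})\Big\}.\]
If $\cl{Z}$ is fixed, the proportion of the $t$ with $t_i\prec X_i$ which meet $\cl{Z}$ modulo a prime of norm greater than $w$ is $O(w^{-1}+H^{-c})$.
\end{lemma}

We may assume that $\cl{Z}$ is a proper subset modulo every prime, since otherwise the sum and the product both vanish. Then $d_\p\ll N\p^{-1}$ always, and $d_\p\ll N\p^{-2}$ for $\p\nmid b$. Let $w_0=H^\gamma$, with $\gamma$ small.

We first show that a proportion $O(H^{-c})$ of the $t$ meet $\cl{Z}$ modulo a prime of norm exceeding $w_0$. Divide the box into cubes of side $H^\delta$. Two bounded linear combinations $F_1,F_2$ of the defining polynomials are coprime over $K$. After a bounded unimodular substitution, the leading coefficient $a$ of $F_1$ in $t_1$ is a constant. The resultant of $F_1$ and $F_2$ in $t_1$ vanishes for a proportion $O(H^{-\delta})$ of the vectors $(t_2,\ldots,t_r)$. For the others it has $O(1)$ prime factors of norm exceeding $w_0$, and each one which does not divide $a$ confines $t_1$ to $O(1)$ residue classes. There are $O(1)$ large primes dividing $a$. Each accounts for a proportion $O(H^{-c})$, because some defining polynomial is non-zero modulo that prime.

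Residue classes to moduli of norm at most $w_0^2$ are equidistributed, with a power saving. This gives the second assertion. For the first we use the M\"obius function, truncated at $N\fr{d}\le w_0$. The truncation is exact unless $t$ meets $\cl{Z}$ modulo a large prime, or modulo a square-free $\fr{d}$ with $w_0<N\fr{d}\le w_0^2$. The error is then $O(H^\ep)$, except on $\cl{Z}(K)$, where it is $O(w_0)$. Since the sum of $\prod_{\p|\fr{d}}d_\p$ over square-free $\fr{d}$ with $N\fr{d}>w_0$ is $O(w_0^{-1/2}H^\ep)$, the lemma follows.

Our third result concerns factorizations of linear forms. Let $l_\kappa(\ell)$ be affine linear forms in $\ell\in R^r$, each with coprime coefficients in $R_L$, and permuted up to sign by $\Gamma$. Let $1\ll X\ll H^A$, and let $X_\kappa\ll X^A$ be $\Gamma$-invariant. We make two assumptions. The forms $[X_\kappa]^{-1}l_\kappa([X]\ell)$ lie in a fixed compact set of forms which are non-zero at every place. Modulo any prime not dividing a certain $b\ne0$, the $l_\kappa$ are non-constant and define distinct hyperplanes.

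Now fix a surjection $\iota\mapsto\kappa$ of finite $\Gamma$-sets. Let ${\bf T}=(T_\iota)$ run over $\Gamma$-invariant families of powers of 2 with $\prod_{\iota\mapsto\kappa}T_\iota=X_\kappa$. These depend on $s$ free parameters, where $s$ is the number of orbits of $\iota$ less the number of orbits of $\kappa$. We write $\cl{M}({\bf T})$ for the number of solutions of
\[l_\kappa(\ell)=\prod_{\iota\mapsto\kappa}t_\iota\neq0,\qquad \ell\prec X,\quad t_\iota\prec T_\iota,\]
in which the $t_\iota\in R_L$ generate ideals permuted by $\Gamma$ in the same way as their indices.

\begin{lemma}
We have
\[\sum_{\bf T}\cl{M}({\bf T})\ll X^r\cl{L}^s\prod_{\p|b}(1+N\p^{-1})^A.\]
Let $\mu$ be a fixed linear form in the $\log T_\iota$ which is non-constant as a function of the free parameters. If $\mu$ is restricted to an interval of length $W\ge1$, the bound may be multiplied by $(W/\cl{L})^c$.
\end{lemma}

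Finally we need to count roots of quadratic congruences. Put
\[\varrho(y,v)=\prod_{\p|v}\Big(1+\Big(\frac{D}{\p}\Big)\Big),\qquad
\psi(y)=\prod_{\p\nmid D}(1-N\p^{-2})^{-1}\prod_{\p|D}(1-N\p^{-1})^{-1}.\]
Let $\sigma_\p(y,v)\ge0$ be uniformly bounded functions of $\p$-adic integers $y=(y_i)$ and $v$. We assume that they depend on $v$ only through its order, are locally constant in $y$, and satisfy
\begin{equation}\label{ax}
\sigma_\p(y,v)=\left\{\begin{array}{ll}
1+O(N\p^{-2}), & \p\nmid vD,\\
1+(\frac{D}{\p})+O(N\p^{-1}), & \p|v,\;\p\nmid D,\\
1+O(N\p^{-1}), & \p\nmid v,\;\p|D,
\end{array}\right.
\end{equation}
except that $\sigma_\p$ may vanish when the $y_i$ are not coprime in pairs above $\p$.

\begin{lemma}
Let $Y_i,V\ge1$ and $Q^2=\prod Y_i$. Let $y$ run over integral families with $y_i\prec Y_i$ for which $D$ is not a square in $K$, and let $v\prec V$ run over non-zero elements of $R$. Then
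\begin{equation}\label{rootup}
\sum_{y,v}\psi(y)\varrho(y,v)\ll Q^2V.
\end{equation}
If $H^\eta\le Y_i,V\le H^A$, and $F$ is continuous with compact support, then as $H\to\infty$ we have
\begin{equation}\label{rootas}
\sum_{y,v}F(y^*,v^*)\prod_\p\sigma_\p(y,v)=
Q^2V\Big\{\int F\cdot\prod_\p\iint\sigma_\p\,dy\,dv+o(1)\Big\}.
\end{equation}
\end{lemma}

\section{The Proof of Lemmas 7 and 8}

For Lemma 7 we combine Hooley's Fourier bound for his $\Delta$-function \cite{Hoo} with the method of Shiu \cite{Shiu} and of Nair and Tenenbaum \cite{NT}. We may suppose that $X$ is large. Let
\[w(\ell)=1+\sum_\kappa\big|\log(X_\kappa/|l_\kappa(\ell)|)\big|\ll\log X.\]
Since $|t_\iota|\ll T_\iota$, any solution has $\log T_\iota=\log|t_\iota|+O(w(\ell))$. Thus $\ell$ and the ideals $(t_\iota)$ leave $O(w(\ell)^A)$ choices for ${\bf T}$ and the $t_\iota$. Using the Fej\'er kernel, we find that the restricted sum is
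\begin{equation}\label{fej}
\ll W\int_{|\vartheta|\le1/W}\sum_\ell w(\ell)^A
\Big|\sum\exp\{i\vartheta\mu(\log|t_\iota|)\}\Big|\,d\vartheta,
\end{equation}
the innermost sum being over the factorizations into ideals. The unrestricted sum is bounded by the integrand at $\vartheta=0$.

The modulus in (\ref{fej}) is a product $\prod_\p f_\p(\ell)$. Let $\fr{n}$ be the ideal of $R$ determined by $\prod l_\kappa(\ell)$, and let $q$ be the number of forms. If $\p^e\|\fr{n}$, then $f_\p$ is determined modulo $\p^{e+1}$, is at most $(e+1)^A$, and equals 1 for $e=0$. The $\p$-adic density of the condition $\p^e|\fr{n}$ is $O(N\p^{-\lceil e/q\rceil})$.

Divide the range for $\ell$ into cells of normalized diameter about $X^{-\gamma}$ at each place of $S$, where $\gamma$ is small, and put $Z=X^\gamma$. In each cell the residue classes to moduli of norm at most $Z^{10}$ are equidistributed, with relative error $O(Z^{-1})$. We claim that the mean of $\prod f_\p$ over a cell is
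\begin{equation}\label{shiu}
\ll\exp\Big\{\sum_{N\p\le X}\Big(\int f_\p-1\Big)\Big\}.
\end{equation}
The right-hand side is $\gg(\log X)^{-A}$, while $\prod f_\p\ll X^\ep$, so sets of density $O(X^{-c})$ may be ignored. Fix a large integer $j_0$. We may then discard those $\ell$ for which $\fr{n}$ has a factor $\p^e$ with $N\p\le Z^{1/j_0}$ and $N\p^e>Z^{4q/j_0}$.

Order the primes by norm and write $\fr{n}=\fr{a}\fr{c}$, where $\fr{a}$ is the longest initial product of full prime powers with $N\fr{a}\le Z$. Let $j\ge j_0$ be minimal such that all primes of $\fr{c}$ have norm exceeding $Z^{1/(j+1)}$. Then $\fr{c}$ contributes at most $e^{A_1j}$ to $\prod f_\p$, with $A_1$ independent of $j_0$. If $j>j_0$, the primes of $\fr{a}$ have norm at most $Z^{1/j}$. Moreover, in view of the values discarded, we then have $N\fr{a}>Z^{1/2}$, and $Z^{1/j}$ exceeds any prescribed constant if $j_0$ is large enough. An upper bound sieve, applied in the residue classes modulo $\fr{a}^2$, shows that a given $j$ contributes
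\[\ll e^{A_1j}\sum_{\fr{a}}\;\prod_{\p^e\|\fr{a}}\int_{\p^e\|\fr{n}}f_\p
\prod_{\p\nmid\fr{a},\;N\p\le Z^{1/(j+1)}}\int_{\p\nmid\fr{n}}1.\]
For $j=j_0$ this is bounded by (\ref{shiu}). For $j>j_0$ we insert the factor $(N\fr{a}/Z^{1/2})^\sigma$, where $\sigma=2(A_1+1)j/\log Z\le1/(4q)$. Since $\sum_{N\p\le Z^{1/j}}\sigma(\log N\p)/N\p\ll1$, the result is $O(j^Ae^{-j})$ times (\ref{shiu}). The claim follows on summing over $j$.

If $w(\ell)\ge j$, then some normalized form is $O(e^{-cj})$ at some place. This happens in a proportion $O(e^{-cj}+X^{-c})$ of the cells. The weight $w(\ell)^A$ therefore costs only a constant factor.

It remains to estimate (\ref{shiu}). We always have $\int f_\p=1+O(N\p^{-1})$. For $\p\nmid b$ we have
\[\int f_\p\le1+s_\p N\p^{-1}+O(N\p^{-2}),\]
where $s_\p$ is the number of $\iota$ fixed by Frobenius, less the number of $\kappa$ fixed. By Chebotarev's theorem $s_\p$ has mean $s$, and the first assertion follows. For the second, write $\mu=\sum c_\iota\log T_\iota$ with invariant coefficients. Then $a=c_\iota-c_{\iota'}\neq0$ for some $\iota,\iota'$ lying over the same $\kappa$. For primes which split completely in $L$ we may therefore replace $s_\p$ by $s_\p-c\{1-\cos(a\vartheta\log N\p)\}$. By the prime ideal theorem for $L$ this saves a factor $(1+|\vartheta|\log X)^{-c}$. Hence (\ref{fej}) saves $(W/\log X)^c$. As $s\ge1$ in this case, we may replace $\log X$ by $\cl{L}$ in the final bound, and Lemma 7 is proved.

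We turn to Lemma 8. Write $\mathbb{E}$ for $Q^{-2}\sum_y$. Let $\chi_y(\fr{e})=(\frac{D}{\fr{e}})$ for square-free $\fr{e}$, and $\chi_y(\fr{e})=0$ otherwise, so that $\varrho(y,v)=\sum_{\fr{e}|v}\chi_y(\fr{e})$. For square-free $\fr{d}$ we have
\begin{equation}\label{div}
\mathbb{E}\,1_{\fr{d}|D}\ll d(\fr{d})^2/N\fr{d},
\end{equation}
where $d$ is the divisor function. In particular all moments of $\psi$ are bounded. We claim that
\begin{equation}\label{char}
\mathbb{E}\Big|\sum_{X\le N\fr{e}<2X}a_{\fr{e}}\chi_y(\fr{e})\Big|^2\ll X^{2-c}
\end{equation}
for bounded $a_{\fr{e}}$ and $X\le Q^A$. Estimates of this kind go back to Heilbronn \cite{Hei}, and we use H\"older's inequality as in \cite{FIMR}.

Suppose first that $X\le Q^\gamma$, with $\gamma$ small. We extend the sum to all $y$ in the box, and expand the square. Some $Y_i$ is at least $Q^{1/2}$. For $\fr{e}\ne\fr{e}'$ the product $\chi_y(\fr{e})\chi_y(\fr{e}')$ is a multiple of a non-principal character of $y_i$, because the norm is surjective on residue fields. It therefore has mean $O(Q^{-c})$, and (\ref{char}) follows.

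Now let $Q^\gamma<X\le Q^A$. By the divisor bound it is enough to show that
\[\Sigma=\sum_{0\neq D\prec Q^2}\Big|\sum_{\fr{e}}a_{\fr{e}}\Big(\frac{D}{\fr{e}}\Big)\Big|\ll Q^{2+\ep}X^{1-c}.\]
Remove the modulus signs, apply H\"older's inequality with exponent $j$ to the sum over $\fr{e}$, and collect the products $D'=D_1\cdots D_j$. This gives
\[\Sigma^j\ll X^{j-1}Q^\ep\sum_{D'\prec Q^{2j}}\Big|\sum_{\fr{e}}a'_{\fr{e}}\Big(\frac{D'}{\fr{e}}\Big)\Big|\]
with $|a'_{\fr{e}}|\le1$. For large $j$ the previous argument bounds the last sum by $O(Q^{2j}X^{1-c})$, as required.

If $a_{\fr{e}}$ is a monotonic function of $N\fr{e}$ then (\ref{char}) holds for all $X$. Indeed $D$ is not a square, so the convexity bound for Hecke $L$-functions shows that the inner sum is $O(Q^{O(1)}X^{1-c})$. Since the number of ideals of norm at most $V'/N\fr{e}$ is monotonic in $N\fr{e}$, Cauchy's inequality now yields
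\[\mathbb{E}\,\psi(y)\sum_{N\fr{v}\le V'}\varrho(y,\fr{v})\ll V'.\]
An ideal $\fr{v}$ has $O((V/N\fr{v})^{1/2})$ generators $v\prec V$, and (\ref{rootup}) follows.

For (\ref{rootas}) we may take $F=F_1(y^*)F_2(v^*)$, by approximation and positivity. Define $k_\p(y,e)$ by
\[\sum_{e\ge0}k_\p(y,e)t^e=\frac{1-t}{1+\chi_y(\p)t}\sum_{e\ge0}\sigma_\p(y,\p^e)t^e,\]
and put $k_y(\fr{f})=\prod_\p k_\p(y,{\rm ord}_\p\fr{f})$. Then $\prod_\p\sigma_\p=\sum_{\fr{e}\fr{f}|v}\chi_y(\fr{e})k_y(\fr{f})$. From (\ref{ax}) we have
\[k_y(\fr{f})\ll\psi(y)^Ad(\fr{f})^A\prod_{\p|\fr{f},\;\p\nmid D}N\p^{-1},\]
whence $(\mathbb{E}|k_y(\fr{f})|^2)^{1/2}\ll d(\fr{f})^A\prod_{\p|\fr{f}}N\p^{-1/4}$, by (\ref{div}). The sum of $F_2(v^*)$ over non-zero $v\in\fr{e}\fr{f}$ is $O(V/N(\fr{e}\fr{f}))$, and is empty unless $N\fr{e}\ll V$. By (\ref{char}) and Cauchy's inequality, the terms with $N(\fr{e}\fr{f})>w$ therefore contribute $O(Q^2Vw^{-c})$.

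For fixed $\fr{e}$ and $\fr{f}$ we may omit the primes of norm greater than $w'$ from the product $k_y(\fr{f})$. The mean error is $O(w'^{-c})+o(1)$, by (\ref{ax}), (\ref{div}) and the last part of Lemma 6. What is left is periodic in $y$, so its mean tends to the corresponding integral. We let $w'$, and then $w$, tend to infinity. The resulting series converges absolutely, since $\int\chi_y(\p)k_\p(y,0)dy\ll N\p^{-1}$. Taking $t=N\p^{-1}$ above, we see that its Euler factors are $\iint\sigma_\p$. This proves Lemma 8.

\section{Proof of the Upper Bound}

In this section we prove Lemma 2. For each of the three ranges we introduce a family of lattices, which will be used again in \S 7.

\medskip
{\bf The first range.} Fix the $z_{ij}$, which can be done in $O(P)$ ways. Then $y$ is a primitive vector in the lattice of rank 3 defined by (\ref{lin}). The coefficients of this equation are coprime, and after normalization they are not all small at any place. Hence $\Omega\asymp Q^2/T=H/P$.

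Let $\lambda$ be a power of 2 with $\lambda\asymp\lambda_3$, and let $t_3$ be the last coordinate for the basis of Lemma 5. The lattice contains the vectors $s_{ij}$ given by
\[y_i=z_{ik}z_{il},\qquad y_j=z_{jk}z_{jl},\qquad y_k=y_l=0.\]
They span it over $L$, and $z_{ij}s_{ij}+z_{jk}s_{jk}+z_{ki}s_{ki}=0$. Thus the integers $\ell_{ij}=z_{ij}t_3(s_{ij})$ are not all zero, and
\begin{equation}\label{dual}
\ell_{ij}+\ell_{jk}+\ell_{ki}=0,\qquad \ell_{ij}/z_{ij}\prec X/Z_{ij},\qquad
\mbox{where }X=\frac{P}{\lambda T}.
\end{equation}
Let $\cl{I}$ be the $\Gamma$-stable set of pairs with $\ell_{ij}\neq0$, and let $P_{\cl{I}}$ be the product of the corresponding $Z_{ij}$. Then $\ell$ lies in a free $R$-module of rank $r$, and
\begin{equation}\label{PI}
P_{\cl{I}}=J\lambda^rX^r,
\end{equation}
with the following possibilities.
\[\begin{array}{c|cccc}
\mbox{pairs not in }\cl{I} & \mbox{none} & ij & ij,\,ik,\,jk & ij,\,kl\\ \hline
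r&3&2&1&1\\
J& H/P & Q/Z_{ij} & Y_l & V_{ij}
\end{array}\]
In the last two cases $t_3$ is proportional to $y_l$ or to $v_{ij}$ respectively.

Now suppose that every $V_{ij}\le Q$. Then $J\ge1$ in all cases, by (\ref{sizes}). A lattice contributes $O(H/P)$ to $\cl{N}(\beta)$, unless $\lambda\ge1$ and all its relevant points have $t_3=0$. In that event it contributes $O(\lambda H/P)$, and there are no admissible points unless $r\ge2$. Hence
\[\frac{\cl{N}(\beta)}{H}\ll1+\sum_{\cl{I}:\,r\ge2}\;\sum_{\lambda\ge1}\frac{\cl{M}}{J\lambda X^r},\]
where $\cl{M}$ counts the choices for $\ell$ and for the $z_{ij}$ with $ij\in\cl{I}$. The first term is satisfactory for Lemma 2.

For the second we use Lemma 7, with $b=1$. When $r=3$ the factorizations are $\ell_{ij}=z_{ij}\cdot(\ell_{ij}/z_{ij})$, and $s=\rho-1$. When $r=2$, with $\ell_{12}=0$ say, they are
\[\ell_{34}=z_{34}t,\qquad \ell_{13}=z_{13}z_{23}t',\qquad\ell_{14}=z_{14}z_{24}t'',\]
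and $s=\rho-2$. The cofactors are integral and have the correct sizes, by (\ref{dual}) and (\ref{cop}). Fix $H$, $J$ and $\lambda$. If $r=3$ then $P$ and $X$ are determined. If $r=2$ there are $O(\cl{L})$ values for $X$. In both cases (\ref{PI}) fixes $P_{\cl{I}}$, and $\beta$ is determined by the $Z_{ij}$ with $ij\in\cl{I}$. Lemma 7, with $\mu=\log P_{\cl{I}}$ and $W=1$, therefore gives $\sum_\beta\cl{M}X^{-r}\ll\cl{L}^{\rho-1-c}$. This is satisfactory on summing over powers of two, $J$ and $\lambda$.

\medskip
{\bf The second range.} Suppose that $V_{12}>Q\ge V_{13},V_{14}$, so that $\Gamma$ fixes the partition $12|34$. Four of the equations (\ref{tor}) read
\[v_{13}\binom{z_{13}}{z_{24}}=\mathsf{A}\binom{z_{14}}{z_{23}},\quad
v_{14}\binom{z_{14}}{z_{23}}=\mathsf{A}^{\rm adj}\binom{z_{13}}{z_{24}},\quad
\mathsf{A}=\begin{pmatrix}y_3z_{12}&y_1z_{34}\\y_2z_{34}&y_4z_{12}\end{pmatrix}.\]
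By a {\em base point} we mean a solution $(y,z_{12},z_{34},v_{13},v_{14})$ of
\begin{equation}\label{base}
z_{12}^2y_3y_4-z_{34}^2y_1y_2=v_{13}v_{14}
\end{equation}
in non-zero integers, with $D$ not a square, which satisfies the relevant conditions (\ref{cop}) and whose normalization lies in the projection of the support of $f$. Over a base point, $m=(z_{13},z_{14},z_{23},z_{24})$ lies in a plane whose Pl\"ucker coordinates are, up to sign, $v_{13}$, $v_{14}$ and the entries of $\mathsf{A}$. Each row and column of $\mathsf{A}$ is primitive, and is bounded away from zero after normalization. The integral points of the plane thus form a lattice with $\Omega\asymp Z_{14}Z_{23}/V_{13}=V_{12}/Q$. Every such point satisfies (\ref{lin}), and hence gives an integral solution of (\ref{tor}), since $(z_{12},z_{34})=1$.

By (\ref{rank2}) each base point contributes $O(V_{12}/Q)$. Thus $\cl{N}(\beta)/H$ is bounded by a constant times the number of base points divided by $Q^2Z_{12}Z_{34}$. We may suppose that $Y_1Y_2\le Y_3Y_4=X$, and then $V_{13}V_{14}\le Q^2\le X^2$. We apply Lemma 7 to
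\[n_1=y_1y_2,\qquad n_2=y_3y_4,\qquad z_{12}^2n_2-z_{34}^2n_1=v_{13}v_{14}.\]
If $\Gamma$ interchanges the pairs 12 and 34, we fix $z_{12},z_{34}$ and take $\ell=(n_1,n_2)$. Otherwise we fix $y_1,y_2$ as well, omit the first equation, and take $\ell=n_2$. The hypotheses follow from (\ref{cop}), with $b$ the norm of the product of the fixed variables. The sum of $X^r\prod_{\p|b}(1+N\p^{-1})^A$ over these variables is $O(Q^2Z_{12}Z_{34})$, as in (\ref{div}).

For given $H$ the box depends on $\rho-1$ parameters, namely the $Y_i$, $V_{13}$ and $V_{14}$. Once $X$ and the sizes of the fixed variables are given, there remain just the $s$ free parameters of Lemma 7. If $\mu$ depends on these we use the second part of that lemma. If not, the condition $|\mu|\le W$ leaves $O(W\cl{L}^{\rho-2-s})$ choices for the other parameters, and we use the first part. Since we may assume that $W\ll\cl{L}$, the result is satisfactory in either case.

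\medskip
{\bf The third range.} Here at least two of $V_{12},V_{13},V_{14}$ exceed $Q$, and we shall show that $\cl{N}(\beta)\ll H$. We construct a scheme $\cl{W}$ over $\cl{Y}$, carrying a scalar $v$ of size $V$, a vector $m$ with $2n$ coordinates of sizes $M_{ij}$, and a linear map $\theta$ depending only on $y$, such that
\begin{equation}\label{wedge}
\theta^2=D,\qquad m\wedge\theta m=v\Pi.
\end{equation}

{\em Case} (a): $\Gamma$ fixes a partition. We may suppose that it fixes $12|34$ and that $V_{13},V_{14}>Q$. We take $\cl{W}=\cl{Y}$, $n=2$, $v=v_{12}$ and $m=(z_{13},z_{14},z_{23},z_{24})$, with
\[\theta m=-(y_1y_3z_{24},\;y_1y_4z_{23},\;y_2y_3z_{14},\;y_2y_4z_{13}).\]
By (\ref{tor}) and (\ref{quad}) we have (\ref{wedge}), the coordinates of $\Pi$ being, up to sign, $v_{13}$, $v_{14}$ and the entries of $\mathsf{A}$. After multiplying $v$ by a fixed unit of $R_L$ we regard it as an element of $R$. We put $f'=f$, $\omega'=\omega$ and $\cl{N}'=\cl{N}(\beta)$.

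{\em Case} (b): $\Gamma$ is transitive on the partitions. We take $n=3$, six new variables $m_{ij}=m_{ji}$, and $(\theta m)_{ij}=y_ky_lm_{kl}$. For any $y$, $m$ and $v\neq0$ define $z_{ij}$ and $v_{ij}$ by
\begin{equation}\label{par}
vz_{ij}=y_im_{ik}m_{il}-y_jm_{jk}m_{jl},\qquad vv_{ij}=y_iy_jm_{ij}^2-y_ky_lm_{kl}^2.
\end{equation}
On multiplying out one finds that (\ref{tor}), (\ref{quad}) and (\ref{wedge}) hold, with
\[\Pi_{ij,kl}=v_{ij},\qquad\Pi_{ik,kj}=y_lz_{ij}.\]
In general $\Pi$ confines $m$ to a plane, and $m$ then determines $v$. The image of (\ref{par}) therefore has dimension 9, and is dense in $\cl{Y}$. It follows that at every point of $\cl{Y}$ the non-zero bivector $\Pi$ defines a plane, on which $\theta$ acts with trace zero. These planes form a vector bundle, and (\ref{wedge}) defines a quadratic form $v$ on it, of discriminant $4D$. The form does not vanish identically on any fibre. For otherwise $\theta=0$ on that plane, and $y_1=0$, say. Then $m_{34}=0$ on the plane, so that $v_{12}=0$, contradicting $(v_{12},D)=1$.

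Let $\cl{W}$ be the open part of the bundle on which $m$ is primitive and $(v,D)=1$. Let $\omega'$ be the product of $\omega$ and the form on the fibres for which $\Pi$ has area 1. Choose $V=H^{10}$, and define $M_{ij}$ by $Y_iY_jM_{ij}^2=VV_{ij}$. Let $f'=ff_0$, where $f_0\ge0$ is smooth, has compact support on which $v\neq0$ at every place, and has integral 1 on each fibre over the support of $f$. Let $\cl{N}'$ be the sum of $\psi(y)f'$, in normalized coordinates, over the points of $\cl{W}(R)$ above admissible points.

The lattice in a fibre has $\Omega\asymp V/Q$ and $\lambda_1\gg(VH)^{-1/2}$, so that $\lambda_2\ll H^{-1}$. The product of the local densities of $\cl{W}$ in it is $\psi(y)^{-1}$. Thus Lemma 6 gives
\[\cl{N}'=\{1+O(H^{-c})\}\frac{V}{Q}\,\cl{N}(\beta).\]

We can now treat the two cases together. The vector $m$ consists of $n$ blocks $m_a=(m_{ij},m_{kl})$, indexed by partitions $a=ij|kl$, and each block is preserved by $\theta$. We have $M_{ij}M_{kl}=VW_a$, where the $W_a>1$ are $n$ of the ratios $V_{1j}/Q$. In both cases
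\begin{equation}\label{NN}
\frac{\cl{N}'}{Q^2V\prod W_a}=\{1+O(H^{-c})\}\frac{\cl{N}(\beta)}{H}.
\end{equation}

Fix $y$, with the $y_i$ coprime in pairs, and fix $v\neq0$ coprime to $D$. At a point of $\cl{W}(R)$ the vector $m$ is primitive. So by (\ref{wedge}) there is a unique $r$ modulo $v$ such that $m$ lies in the lattice
\[\ssl=\{m:\;\theta m\equiv rm\pmod{v}\}.\]
We have $r^2\equiv D\pmod{v}$, so there are $\varrho(y,v)$ possible $r$. The lattice has index $|v|^n$. It is a direct sum of lattices $\ssl_a$, one for each orbit of blocks, and $\ssl_a$ has rank 2 over $R_F$, where $F$ is the field of definition of $a$.

Conversely, if $m\in\ssl$ then $\Pi=m\wedge v^{-1}(\theta m-rm)$ is integral. Since the $y_i$ are coprime we obtain an integral solution of (\ref{tor}), and we have a point of $\cl{W}(R)$ exactly when (\ref{cop}) holds. In that case $m_a$ is primitive in $\ssl_a$. For otherwise some prime would divide every coordinate of $\Pi$ which involves the block $a$, and hence two of the $z_{ij}$.

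On the support of $f'$, at each place, $m_a^*$ is bounded and bounded away from zero, and the quadratic form $\det(m_a^*,\theta m_a^*)$ is $O(v^*)$. If $v^*$ is small at that place then the discriminant $4D^*$ is not. Hence $m_a^*$ lies in one of at most two parallelograms centred at the origin, of area $O(v^*)$. Applying Lemma 5 relative to each product of such parallelograms we get $\Omega\ll W_a$. As in (\ref{rank2}), it follows that the pair $(y,v)$ contributes
\begin{equation}\label{pair}
\ll\varrho(y,v)\prod_aW_a
\end{equation}
points. Now (\ref{rootup}) and (\ref{NN}) give $\cl{N}(\beta)\ll H$. This completes the proof of Lemma 2.

\section{Proof of the Asymptotic Formula}

It remains to prove Lemma 3, in which we may take $f$ to be smooth. Let $\delta>0$ be small in terms of $\eta$, and call a lattice {\em good} if all its $\lambda_i$ are at most $H^{-\delta}$. Lemma 6 applies to good lattices, in the basis of Lemma 5. The points with a zero coordinate lie on hypersurfaces, and are absorbed by its error term.

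\medskip
{\bf The first range.} We prove the formula under the hypothesis
\begin{equation}\label{wide}
Y_i,\;\;Z_{ij},\;\;V_{ij},\;\;H/P,\;\;Q/Z_{ij}\;\ge H^\eta,
\end{equation}
which by (\ref{sizes}) includes the case in which every $V_{ij}\le QH^{-\eta}$. By (\ref{dual}), (\ref{PI}) and the divisor bound, the number of $z$ with given $\lambda$ and $\cl{I}$ is
\[\ll H^\ep X^rP/P_{\cl{I}}\le H^{\ep-\eta}\lambda^{-r}P.\]
Each contributes $O((1+\lambda)H/P)$. The lattices which are not good therefore contribute $O(H^{1-c})$.

For a good lattice, the conditions (\ref{cop}) exclude a set of codimension 2 modulo each $\p\nmid\Delta^2$. Modulo such a prime $D$ is, geometrically, a product of four distinct linear forms. It is thus a square for at most two thirds of the residue classes if $N\p$ is large. Using arbitrarily many such primes, of norm $O(\cl{L})$, we see that $D$ is a square at only $o(H/P)$ points. Lemma 6 now gives
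\[\cl{N}(\beta)=\frac{H}{P}\sum_zF(z^*)\prod_\p\sigma_\p(z)+o(H).\]
Here $F$ is the integral of $f$ along the fibres, and $\sigma_\p(z)\in[0,1]$ is the density of $\cl{Y}$ in the fibre modulo $\p$. If the $z_{ij}$ are coprime in pairs above $\p$, then $1-\sigma_\p(z)$ is $O(N\p^{-1})$ for $\p|\Delta^2$, and $O(N\p^{-2})$ otherwise. By the last part of Lemma 6 we may omit the primes of norm exceeding $w$, with mean error $O(w^{-1})+o(1)$. The remaining product is periodic in $z$. On summing, and letting $w\to\infty$, we get $\cl{N}(\beta)=\{I(f)+o(1)\}H$.

\medskip
{\bf The second range.} Now $V_{12}\ge QH^\eta$ and $V_{13},V_{14}\le QH^{-\eta}$. Divide the four sizes $Z_{13},Z_{14},Z_{23},Z_{24}$ by $t\ge1$, and $V_{12}$ by $t^2$. This changes neither the base points nor their lattices, except that the $\lambda_i$ are multiplied by $t$. We mark the new sizes with a dash, and increase $t$ until either $V_{12}'=Q$ or one of the four sizes is 1. At this moment $t\ge H^{\eta/2}$, and we claim that
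\[H'\le Q^3H^{-\eta},\qquad Z'_{ij}\le QH^{-\eta}\quad\mbox{for all }i,j.\]
If $V_{12}'=Q$ this follows from (\ref{sizes}). If $Z'_{13}=1$, say, then
\[Z_{24}'=\frac{Q}{Y_1Y_3},\qquad H'=QZ_{24}'V_{13},\qquad
Y_3Z_{12}Z_{14}'=Y_1Z_{23}'Z_{34}=V_{13},\]
and it follows again. We now decrease $t$ to a power of 2, by a factor of about $H^{\eta/4}$. The resulting box $\beta'$ has $V'_{12}\gg QH^{\eta/2}$, and satisfies (\ref{wide}) with a smaller $\eta$. It is therefore enough to show that
\begin{equation}\label{trans}
\cl{N}(\beta)/H=\cl{N}(\beta')/H'+O(H^{-c}).
\end{equation}

Put $N_0=Q^2Z_{12}Z_{34}=QV_{13}V_{14}$. By (\ref{base}) there are $O(N_0H^\ep)$ base points. Modulo a prime dividing none of their coordinates, the four entries of $m$ are pairwise independent forms on the plane, so that (\ref{cop}) excludes only the origin. If the lattice is good for $\beta'$ it is good for $\beta$. Lemma 6 then applies to both boxes, with the same local densities, and the main terms are in the ratio $t^2=H/H'$. In view of (\ref{rank2}), we will have (\ref{trans}) once we show that $O(N_0H^{-c})$ base points have a lattice which is not good for $\beta'$.

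There are $O(QH^\ep)$ values of $y$ for which $D$ is a square in $L$, and these may be discarded. For any other such base point consider the vector $m=e_1$, for which $\lambda_1\ll H^\delta Q/V_{12}'$. Suppose that $z_{13}$, say, vanishes at $e_1$. Since the rows and columns of $\mathsf{A}$ are primitive, $z_{13}$ is a primitive form on the lattice, so its value at $e_2$ is a unit. The normalized form is bounded away from zero at each place, so this value has modulus $\asymp\lambda_2Z_{13}'$. Then $\lambda_2\ll H^{-\eta/4}$ and the lattice is good, contrary to assumption.

Thus $e_1$ gives a solution of (\ref{tor}) with all $z_{ij}\neq0$. It is admissible, by (\ref{quad}), because $D$ is not a square in $L$. Moreover
\[\|x\|\ll\lambda_1^2H'\ll H^{2\delta}N_0Q/V_{12}'\ll N_0H^{-c}.\]
Lemma 4 now gives the required bound.

\medskip
{\bf The third range.} Here every $W_a\ge H^\eta$. By (\ref{pair}), and (\ref{rootas}) with $\prod\sigma_\p=\varrho$, the points for which $v^*$ is very small at some place contribute arbitrarily little. We may therefore assume in case (a), as in case (b), that $v\neq0$ at every place on the support of $f'$.

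Where $v\neq0$, the functions $(y,v,m)$ identify $\cl{W}$ with an open subset of affine space. The divisor $v=0$ is irreducible and $\cl{W}$ has only constant units. Hence $\omega'$ is a constant multiple of $v^jdy\,dv\,dm$ for some $j$, and homogeneity shows that $j=-n$. By the product formula the constant may be ignored.

Call a pair $(y,v)$ {\em bad} if $D$ is a square in $L$, or if one of its lattices $\ssl_a$ is not good. We shall prove below that
\begin{equation}\label{bad}
\#\{\mbox{bad pairs}\}\ll Q^2VH^{-c}.
\end{equation}
For the other pairs we apply Lemma 6 to $\ssl$. Each $z_{ij}$ is either a coordinate of $m$, or $v^{-1}$ times a binomial which is bilinear in two blocks. For $\p\nmid vD$ these are distinct irreducible polynomials, so (\ref{cop}) fails in codimension 2. For $\p|D$ none of them vanishes identically, since the $y_i$ are coprime. The same holds for $\p|v$. Indeed each block of $\ssl$ has determinant $v$, so the bilinear forms have unit determinant at $\p$ on these blocks, while an eigenvector of $\theta$ in a block has both coordinates non-zero.

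Let $\sigma_\p(y,v)$ be the sum of the local densities of $\cl{W}$ in $\ssl$ over the $\p$-adic choices for $r$, multiplied in case (b) by the local factor of $\psi$. We take it to be zero if $y$ and $v$ violate our coprimality conditions above $\p$. We have just shown that (\ref{ax}) holds. Also $\sigma_\p$ depends on $v$ only through its order, since multiplying $v$ by a unit preserves (\ref{cop}). Using (\ref{pair}) and (\ref{bad}) for the bad pairs, we obtain
\[\frac{\cl{N}'}{\prod W_a}=\sum_{y,v}F(y^*,v^*)\prod_\p\sigma_\p(y,v)+O(Q^2VH^{-c}),\]
where $F=|v^*|^{-n}\int f'\,dm^*$. From the shape of $\omega'$, and the choice of $f_0$ and $\psi$, we have
\[\int F=\int f\,|\omega|,\qquad\iint\sigma_\p\,dy\,dv=\#\cl{Y}(R/\p)N\p^{-9}.\]
Thus Lemma 3 follows from (\ref{rootas}) and (\ref{NN}).

We have still to prove (\ref{bad}). As before we may suppose that $D$ is not a square in $L$, so that $\det(m_a,\theta m_a)\ne0$ for any non-zero block. Some $\ssl_a$ has $\lambda_1\ll H^\delta/W_a$. It therefore contains a non-zero vector with
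\[m_{ij}\prec M_{ij}'=\frac{H^\delta V}{M_{kl}},\qquad M_{ij}'M_{kl}'=\frac{V}{\Theta},\qquad
\Theta=W_aH^{-2\delta}\ge H^{\eta/2}.\]
Neither coordinate vanishes. For if $m_{kl}=0$ then $v|m_{ij}$, which is impossible since $|v|\asymp V$ and $M_{kl}\ge H^\eta$.

If $\Gamma$ fixes $a$, there are $O(Q^2V/\Theta)$ choices for $y$ and $m_a$. Since $v$ divides $\det(m_a,\theta m_a)$, the divisor bound gives (\ref{bad}). Otherwise all $n$ blocks are conjugate, and we have a complete vector $m\in\ssl$. This gives a solution of (\ref{tor}) with every $v_{ij}\ne0$. It lies in the box obtained from $\beta$ by keeping the $Y_i$ and replacing the $n$ sizes $QW_a$ by $Q/\Theta$. There are four possibilities.

(i) {\em Case} (a), {\em with no $z_{ij}$ zero.} Here $\|x\|\ll Q^2V/\Theta^2$, and Lemma 4 suffices.

(ii) {\em Case} (a), {\em with $z_{12}=0$, say.} Then $z_{34}\ne0$ by (\ref{base}), so $\Gamma$ fixes the pair 12. Thus $y_2z_{13}z_{14}=y_1z_{23}z_{24}$ is a non-zero element of $R$, of size $\prec(Y_1Y_2)^{1/2}V/\Theta$. Together with $y_3$ and $y_4$ it determines $y$, $m$ and $v$ in $O(H^\ep)$ ways. This gives $O(H^\ep Q^2V/\Theta)$ pairs.

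(iii) {\em Case} (b), {\em with no $z_{ij}$ zero.} Let $gR$ be the content of $\Pi$, and put $\gamma=|g|/\|\Pi^*\|$, where we normalize by the new box. Then $1\le|g|\ll\gamma\ll H^A$. Since
\[x_i=(y_kz_{ij})(y_lz_{ik})(y_jz_{il})\]
is a product of three coordinates of $\Pi$, the vector $x/g^3$ is integral, and $\|x/g^3\|\ll(Q/\Theta\gamma)^3$. By Lemma 4 and the divisor bound, a dyadic range for $\gamma$ contains $O(H^\ep Q^3\Theta^{-3}\gamma^{-2})$ solutions of (\ref{tor}). For each of them $m$ lies in the plane of $\Pi$, and determines $v$. Relative to the sizes $M_{ij}'$, the integral points of this plane have $\Omega\asymp\gamma V/Q$. They also have $\lambda_2\ll1$, since the plane is spanned by the columns of the alternating matrix $\Pi\prec H^2$, while $M_{ij}'\ge H^4$. Hence there are $O(\gamma V/Q)$ choices for $m$, and $O(H^\ep Q^2V/\Theta^3)$ pairs in all.

(iv) {\em Case} (b), {\em with some $z_{ij}$ zero.} Put $t_i=y_im_{ij}m_{ik}m_{il}$, so that $vz_{ij}m_{ij}=t_i-t_j$. The $t_i$ are not all equal, by (\ref{quad}). Now $\Gamma$ contains a 3-cycle, say $(123)$, so we must have $t_1=t_2=t_3\ne t_4$, and $\Gamma$ fixes the index 4. It follows that
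\[y_1m_{14}/m_{23}=t_1/(m_{12}m_{13}m_{23})\in K.\]
Write $(y_1m_{14},m_{23})=g(s,s')$, where $s,s'\in R$ are coprime and $g$ is an integer in the cubic field of definition of $y_1$. After adjusting by a unit of $R$ we have
\[g\prec G_0,\qquad s\prec Y_1M_{14}'/G_0,\qquad s'\prec M_{23}'/G_0\]
for some power of two $G_0\ll H^A$. There are thus $O(Y_1Y_4V\Theta^{-1}G_0^{-2})$ choices for $s$, $s'$ and $y_4$. Let $\fr{g}$ be the ideal of $R$ of largest norm which divides $g$. Since $y_1|gs$, we may count the pairs $(y_1,\fr{g})$ either through $g$ or directly. Their number is therefore
\[\ll H^\ep\min(G_0^3,\;G_0Y_1^3)\le H^\ep G_0^2Y_1^{3/2}.\]
Finally (\ref{par}) gives $y_1vv_{14}=g^2(y_4s^2-y_1y_2y_3s'^2)\neq0$. Hence $v$ divides $\fr{g}^2(y_4s^2-y_1y_2y_3s'^2)$, and has $O(H^\ep)$ values. The total is
\[\ll H^\ep Y_1^{5/2}Y_4V/\Theta\le H^\ep Q^2V/\Theta.\]

This establishes (\ref{bad}), and with it Lemma 3 and both theorems.

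\end{document}
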